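\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\e}{\varepsilon}
\newcommand{\tk}{\tilde\kappa}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\Mod}{Mod}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{A Markovian characterization of Liouville quantum gravity:\\ the converse of the mating of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

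\begin{document}
\maketitle

\begin{abstract}
When $\kappa=16/\gamma^2$, an independent space-filling $\SLE_\kappa$ cuts the $\gamma$-quantum cone into two independent surfaces. We prove the converse for every $\kappa>4$: a stationary, scale invariant random measure on the plane which is cut into independent surfaces in this way is the area measure of the $\gamma$-quantum cone. No field, moment bound or boundary length is assumed. When boundary lengths are given and the welding is unique, the assumption that the curve is an independent SLE can be dropped as well. The Gaussian free field, the SLE curve, their independence and the relation $\kappa=16/\gamma^2$ then all follow from stationarity, scaling and the Markov property.
\end{abstract}

\section{Introduction}

The Schramm--Loewner evolution (SLE) was found from axioms. Conformal invariance and a Markov property leave only a one-parameter family of random curves~\cite{Sch00}. Liouville quantum gravity (LQG) was found from a formula. Its area measure is $e^{\gamma h}dz$, where $h$ is a Gaussian free field (GFF)~\cite{Pol81,DS11}.

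The Markov property of LQG came later, in the form of the \emph{conformal welding} theorems: an independent SLE with the matching parameter cuts an LQG surface into pieces which are independent given their boundary lengths. This was proved for infinite surfaces in~\cite{She16,DMS21}, for quantum disks in~\cite{AHS23}, and for forested disks and non-simple multiple SLE by Ang, Holden, Sun and Yu~\cite{AHSY23}. Each of these results starts from the free field and ends with independence.

For random planar maps the order is the opposite. The independence of the two sides of an interface is immediate from the definition of the model, and no Gaussian field is in sight. It is therefore natural to ask whether this independence \emph{forces} the surface to be LQG, as Schramm's axioms force a curve to be SLE. We prove that it does, for every $\gamma\in(0,2)$.

\subsection{Random measures cut by SLE}

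A \emph{Peano curve} is a continuous surjection $\eta:\R\to\C$ with $\eta(0)=0$ and $|\eta(t)|\to\infty$ as $|t|\to\infty$. Its \emph{frontier} at time $t$ is $\partial\eta((-\infty,t])$. For a compact interval $I$ we call $\eta(I)$ a \emph{cell}. The \emph{surface} $S_I$ is the interior of this cell together with the parametrized curve, viewed up to conformal maps. When $\eta$ is a space-filling SLE, the surface also has two marked \emph{corners}, where the left (resp.\ right) frontiers at the two endpoints of $I$ merge. See Section~\ref{subsec:surfaces} for details. For any interval $I$, let $\cF_I$ be the $\sigma$-algebra generated by the surfaces of the compact subintervals of $I$.

Consider the following properties, in which curves are compared modulo the maps $z\mapsto az$, $a\in\C\setminus\{0\}$.
\begin{itemize}
\item[(STAT)] \emph{Stationarity}: $\eta(t+\cdot)-\eta(t)$ has the law of $\eta$ for every $t\in\R$.
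\item[(SCAL)] \emph{Scaling}: $\eta(c\,\cdot)$ has the law of $\eta$ for every $c>0$.
\item[(MARK)] \emph{Markov property}: $\cF_{(-\infty,0]}$ and $\cF_{[0,\infty)}$ are independent.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $\kappa>4$ and $\gamma=4/\sqrt\kappa$. Let $\mu$ be a random locally finite, non-atomic measure with full support on $\C$, and let $\eta$ be an independent whole-plane space-filling $\SLE_\kappa$ from $\infty$ to $\infty$. Suppose that the parts of $\eta$ before and after the origin both have infinite mass, and parametrize $\eta$ by $\mu$-mass with $\eta(0)=0$.

Then \textup{(STAT)}, \textup{(SCAL)} and \textup{(MARK)} hold if and only if $\mu$ has the law of the area measure of the $\gamma$-quantum cone, modulo the maps $z\mapsto az$.
\end{theorem}

The first two properties only say that the origin is a typical point and that there is no preferred unit of mass. Lebesgue measure has both. It is (MARK) that produces the Gaussian free field and fixes the value of $\gamma$. For $\kappa\in(4,8)$, the theorem shows that the two halves must be quantum wedges of weight $2-\gamma^2/2$. This wedge is the welding of two forested lines, on which the results of~\cite{AHSY23} are built.

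\subsection{Markovian conformal weldings}

In our second result the curve is not assumed to be an SLE, nor to be independent of the area measure. Instead we assume that the cells are welded along boundary lengths.

A \emph{chord} of a continuous function $L:\R\to\R$ is a pair $s<t$ with $L_s=L_t=\min_{[s,t]}L$. A continuous path $Z=(L,R)$ with $Z_0=0$ \emph{codes} $\eta$ if, for $s\ne t$, we have $\eta(s)=\eta(t)$ exactly when $s$ and $t$ are joined by a finite chain of chords of $L$ and $R$. The three properties extend to a pair $(\eta,Z)$. In (STAT) we also replace $Z$ by $Z_{t+\cdot}-Z_t$. In (SCAL) we also replace $Z$ by $c^{-\theta}Z_{c\,\cdot}$, for some fixed $\theta>0$. In (MARK) we include the increments of $Z$ on $I$ in $\cF_I$. We add the requirement that the welding be unique.
\begin{itemize}
\item[(REM)] \emph{Removability}: almost surely, if $K$ is a finite union of frontiers and $U\subset\C$ is open, then every topological embedding $U\to\C$ which is conformal on $U\setminus K$ is conformal on $U$.
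\end{itemize}

\begin{theorem}\label{thm:welding}
Let $\eta$ be a random Peano curve coded by a process $Z$ which is not a.s.\ contained in a fixed line. Suppose that $(\eta,Z)$ satisfies \textup{(STAT)}, \textup{(SCAL)}, \textup{(MARK)} and \textup{(REM)}. Then there are $\gamma\in(0,2)$ and a coupling with a space-filling $\SLE_{16/\gamma^2}$ curve $\eta^\circ$, parametrized by the area of an independent $\gamma$-quantum cone, such that a.s.
\[
\eta=a\eta^\circ\quad\text{or}\quad\eta=a\overline{\eta^\circ}\qquad\text{for some }a\in\C\setminus\{0\}.
\]
The coordinates of $Z$ are constant multiples of the quantum boundary length processes of $\eta^\circ$.
\end{theorem}

Conversely, $\eta^\circ$ has all four properties; see Theorem~\ref{thm:mot} and Lemma~\ref{lem:rem}.

The closest earlier result is due to Gwynne and Miller~\cite{GM17}. For $\kappa\in(4,8)$ they characterize space-filling SLE on LQG by a Markov property. They assume that the surface is a quantum cone, that the unexplored part is a quantum wedge, and that the quantum boundary lengths evolve as the correct Brownian motion. Here these statements are conclusions.

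Markovian characterizations are also known for the conformal loop ensembles~\cite{SW12}, for the Brownian map as a metric space~\cite{MS21}, and for the GFF~\cite{BPR20}. The last of these assumes conformal invariance and an additive decomposition of the field into a harmonic part and an independent part. Shamov~\cite{Sha16} characterizes multiplicative chaos over a given Gaussian field. For mismatched $\gamma$ and $\kappa$, Ang and Gwynne~\cite{AG23} obtain conditional independence given auxiliary fields. The recent convergence theorems~\cite{HY26,OAI26} identify LQG as the conformal limit of particular planar map models. To our knowledge, the LQG measure has not previously been characterized among general random measures.

\subsection{Overview of the proof}

The main difficulty in Theorem~\ref{thm:main} is that no boundary length is given. We know that the past and the future are independent surfaces, but not how they are attached to each other. In Section~\ref{sec:length} we construct the length.

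The times at which the curve visits the left frontier form two regenerative sets, one in the past and one in the future. Their local times give two lengths $\ell^-$ and $\ell^+$ on the frontier, which could a priori be mutually singular. We stop the frontier at an $\ell^-$-typical point. The derivative $d\ell^+/d\ell^-$ at that point is already known from the part of the frontier behind it, so it does not depend on how the frontier continues. Since $\mu$ is independent of the curve, the continuation can be steered along any short branch nearby. All these branches must then have nearly the same ratio of lengths. Scaling makes this exact, and independence makes the ratio deterministic.

Once the lengths match, the boundary length process is a continuous L\'evy process and hence a Brownian motion, as in~\cite{DMS21}. This reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:welding}.

In Section~\ref{sec:rigid} we compare $\eta$ with the LQG surface built from the same Brownian motion. The two differ by a homeomorphism $\Phi$. We show that the distortions of $\Phi$ on disjoint sets are conditionally independent. Every point is then surrounded by small annuli of bounded distortion, so $\Phi$ is quasiconformal by a theorem of Ntalampekos~\cite{Nta21}. Its dilatation vanishes by rotation invariance. The use of independence across annuli to get a uniform bound is taken from~\cite{MQ20,GM20}; see~\cite{KMS23} for its use in removability questions.

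\subsection{Outlook and perspectives}
\begin{itemize}
\item We do not know whether (SCAL) can be dropped from Theorem~\ref{thm:main}, or (REM) from Theorem~\ref{thm:welding}.
\item Theorem~\ref{thm:welding} identifies any self-similar conformal limit of planar maps encoded by walks, provided that its hypotheses pass to the limit. It does not give tightness.
\item Our curves are space-filling. The converse for a single simple interface, and the critical case $\gamma=2$, are not treated here.
\end{itemize}

\section{Preliminaries}

\subsection{Imaginary geometry and space-filling SLE}

Fix $\kappa>4$, and set $\tk=16/\kappa$ and $\chi=2/\sqrt{\tk}-\sqrt{\tk}/2$. Let $\fh$ be a whole-plane GFF modulo $2\pi\chi$. Its germ $\sigma$-algebras at a fixed point and at $\infty$ are trivial. Write $\xi_z$ for its flow line of angle $\pi/2$ from $z$, which is a whole-plane $\SLE_{\tk}(2-\tk)$. These curves merge and form the \emph{left tree}. The angle $-\pi/2$ gives the \emph{right tree}.

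Space-filling $\SLE_\kappa$ is the curve $\eta$ that runs between the two trees. Its law is invariant under translations, rotations and dilations. A fixed point $z$ is a.s.\ visited once, and the frontier at that time consists of the two flow lines from $z$. The past lies on the left of $\xi_z$ and the future on its right. Flow lines touch themselves when $\kappa<6$, so their arcs are always understood as parametrized arcs.

From now on ``flow line'' means a flow line of angle $\pi/2$. We use the following facts from~\cite{MS16,MS17}.
\begin{itemize}
\item[(IG1)] The flow lines stopped on leaving an open set $U$, and the segments of $\eta$ in $U$ with their corners, are determined by $\fh$ on any neighborhood of $\overline U$; see~\cite[Lemma 2.4]{GMS19} and its proof.

\item[(IG2)] A flow line run up to a stopping time is a local set. When we condition on it, we also condition on the germ of the field along it. The field in the complement is then a GFF with flow line boundary data, and the rest of the curve is its flow line from the tip. In a conformal coordinate that sends the tip to $0\in\partial\bbH$, the boundary data are constant on an interval on each side of $0$, and the rest of the curve is continuous and does not return to $0$.

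\item[(IG3)] Condition on two disjoint stopped flow lines. Take a simple path in their complement from the tip of the first to a side of the second, and assign heights along it as if it were a flow line. If the height difference on arrival is zero, then with positive probability the first flow line stays near this path and merges into the second~\cite[Lemmas 3.8, 3.9 and Theorem 1.7]{MS17}.
\end{itemize}

\subsection{Quantum cones and the mating of trees}

Let $h$ be the field of the $\gamma$-quantum cone in the circle average embedding, and let $\mu_h$ be its area measure. On the unit disk $\D$, the field $h$ has the law of a whole-plane GFF plus $-\gamma\log|\cdot|$. The following collects \cite[Theorems 1.9, 1.11 and Section 8.2]{DMS21}, the scale invariance of the cone, and~\cite{GHMS17}.

\begin{theorem}\label{thm:mot}
Let $\gamma\in(0,2)$. Let $\eta^\circ$ be a space-filling $\SLE_{16/\gamma^2}$ independent of $h$ and parametrized by $\mu_h$, and let $Z$ be its left and right quantum boundary length process. Then $Z$ is a Brownian motion with correlation $-\cos(\pi\gamma^2/4)$. It codes $\eta^\circ$, and it determines $(h,\eta^\circ)$ up to the maps $z\mapsto az$. The pair $(\eta^\circ,Z)$ satisfies \textup{(STAT)}, \textup{(SCAL)} and \textup{(MARK)}.

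The past and the future of time $0$ are chains of simply connected domains, with a single domain if $\gamma\le\sqrt2$. Each of these domains, together with its prime ends, is the quotient of a time interval by the chords contained in that interval.
\end{theorem}

\subsection{Surfaces and record sets}\label{subsec:surfaces}

To make $S_I$ a random variable, we encode it by the function $d_I(s,t)$, $s,t\in I$, equal to the hyperbolic distance between $\eta(s)$ and $\eta(t)$ in the interior of $\eta(I)$. We set $d_I(s,t)=\infty$ if the two points are not in the same component. The values at a countable dense set of times determine each component, with the curve inside it, up to conformal and anticonformal maps.

Now let $\eta$ be as in Theorem~\ref{thm:main}. By Fubini's theorem $\mu$-a.e.\ point is visited once, so the parametrization is well defined and $\mu$ is the image of Lebesgue measure under $\eta$. Applying Theorem~\ref{thm:mot} with an auxiliary cone, we see that $\eta$ is coded by a pair $(X,Y)$ which is a time change of a correlated Brownian motion. We use $(X,Y)$ only to describe the topology of $\eta$. The corners of $S_I$ are recorded as the times at which $X$ and $Y$ attain their minima on $I$. Define the \emph{record sets}
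\[
A_s^+=\{t\ge s:X_t=\min\nolimits_{[s,t]}X\},\qquad A_s^-=\{t\le s:X_t=\min\nolimits_{[t,s]}X\}.
\]
They are determined by the corners, and do not depend on the auxiliary cone. The left frontier at time $s$ is $\xi^s=\eta(A_s^+)=\eta(A_s^-)$. Each gap of $A_s^+$ (resp.\ $A_s^-$) is a chord of $X$. Its cell is a \emph{subtree} of the left tree, attached to $\xi^s$ on the future (resp.\ past) side, and the mass of this subtree is the length of the gap.

\begin{lemma}\label{lem:strong}
Assume \textup{(STAT)} and \textup{(MARK)}. Let $T$ be a finite stopping time of the right-continuous filtration generated by $(\cF_{(-\infty,t]})_{t\in\R}$. Then the surfaces $S_{T+I}$, for compact $I\subset(0,\infty)$, are independent of the stopped $\sigma$-algebra and, after shifting time by $T$, have the joint law of the $S_I$. The same holds with time reversed.
\end{lemma}
\begin{proof}
Fix $u>0$ and $n$ with $2^{-n}<u$. Let $T_n$ be the first multiple of $2^{-n}$ strictly after $T$. Decomposing over the values of $T_n$ gives the claim for $T_n$. The further shift $T+u-T_n\ge0$ is known at time $T_n$. By stationarity, the surfaces after $T+u$ therefore have the stated law and are independent of the $\sigma$-algebra at $T$. Now let $u\downarrow0$.
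\end{proof}

\subsection{Quasiconformal maps and removability}

A bounded open set $E$ has \emph{eccentricity} at most $H$ if $B\subset E\subset HB$ for some disk $B$, where $HB$ is the concentric disk with $H$ times the radius.

\begin{theorem}[Theorem 1.2 of \cite{Nta21}]\label{thm:ecc}
Let $f:U\to\C$ be an orientation-preserving topological embedding and let $H<\infty$. Suppose that every point of $U$ lies in open sets $E$ of arbitrarily small diameter such that $E$ and $f(E)$ both have eccentricity at most $H$. Then $f$ is quasiconformal.
\end{theorem}

\begin{lemma}\label{lem:rem}
Space-filling $\SLE_\kappa$ satisfies \textup{(REM)} for every $\kappa>4$.
\end{lemma}
\begin{proof}
Apart from its tip, each frontier is contained in the branches of the two trees started from rational points. These branches are locally absolutely continuous with respect to $\SLE_{\tk}$, and $\tk<4$. By~\cite{RS05}, a finite union of frontiers therefore has zero area and is covered by countably many points and boundaries of H\"older domains. Such a set is countably negligible for extremal distances~\cite[Theorems 1.2 and 1.5]{Nta23}. An embedding of an open set which is conformal off it is then quasiconformal~\cite[Theorem 1.3]{Nta21}, and hence conformal.
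\end{proof}

\section{Boundary lengths from the Markov property}\label{sec:length}

Throughout this section $(\mu,\eta)$ is as in Theorem~\ref{thm:main} and satisfies (STAT), (SCAL) and (MARK). We take $\eta$ to be generated by a field $\fh$ independent of $\mu$. Our goal is the following.

\begin{proposition}\label{prop:Z}
There is a process $Z=(L,R)$, with $L$ coding the left tree and $R$ the right tree, such that $(\eta,Z)$ satisfies the hypotheses of Theorem~\ref{thm:welding}.
\end{proposition}

\subsection{The past and future lengths}

An \emph{arc} is a compact non-trivial sub-arc of some $\xi^s$ with $s$ rational. Any such sub-arc of a flow line which does not contain its starting point is an arc. Let $N_\e^+(J)$ and $N_\e^-(J)$ be the numbers of subtrees of mass greater than $\e$ attached to the arc $J$ on its future and past sides.

\begin{lemma}\label{lem:lengths}
There are $\theta_\pm\in(0,1)$ such that a.s.\ the limits
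\[
\ell^\pm(J)=\lim_{\e\to0}\e^{\theta_\pm}N_\e^\pm(J)\in(0,\infty)
\]
exist for all arcs $J$ and define non-atomic measures on each $\xi^s$, $s\in\mathbb Q$. The lengths of $J$ and of its sub-arcs are determined by $J$, $\mu$ and the restriction of $\fh$ to any open set containing $J$.
\end{lemma}
\begin{proof}
If $T\in A_0^+$, then $t>T$ belongs to $A_0^+$ exactly when $t\in A_s^+$ for all $s\in(T,t)$. Hence $A_0^+$ is regenerative by Lemma~\ref{lem:strong}. It is scale invariant, and it is neither $\{0\}$ nor $[0,\infty)$. It is therefore the closed range of a stable subordinator of some index $\theta_+\in(0,1)$~\cite{Ber99}. By the law of large numbers for the jumps, the normalized number of long gaps in $[0,t]$ converges, for all $t$, to a multiple of the local time. This local time is continuous and has support $A_0^+$. The same holds for $A_0^-$, and by stationarity for $A_s^\pm$ with $s$ rational.

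For the last claim, let $U$ be a small neighborhood of $J$. Group the rational points of $U$ according to the point and side at which their flow lines, stopped on leaving $U$, merge into $J$. Except at the endpoints of $J$, each group lies in a single subtree, and it is dense in that subtree if the subtree is contained in $U$. By continuity of $\eta$, all but finitely many of the subtrees attached to $J$ are contained in $U$. So $\mu$ and the stopped flow lines determine $N_\e^\pm$ up to an error bounded in $\e$. Now apply (IG1).
\end{proof}

The main step is to show that the two lengths agree.

\begin{proposition}\label{prop:match}
We have $\theta_+=\theta_-$, and there is a deterministic $c>0$ such that a.s.\ $\ell^+(J)=c\,\ell^-(J)$ for all arcs $J$.
\end{proposition}

\subsection{The frontier near a length-typical point}

Write $\xi=\xi^0=\xi_0$, and let $(p(x))_{x\ge0}$ be its parametrization by $\ell^-$. Then $p(x)=\eta(r(x))$, where $r(x)\le0$ is the inverse local time of $A_0^-$. Each $r(x)$ is a stopping time for the reversed filtration. Put $p=p(1)$ and $r=r(1)$. For $\delta<1/2$, consider the cell
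\[
C_\delta=\eta([r(1+\delta),r(1-\delta)]).
\]
Shift its time interval to start at $0$ and multiply time by $\delta^{-1/\theta_-}$. We call the result the \emph{rescaled surface} of $C_\delta$. By Lemma~\ref{lem:strong} at $r(1-2\delta)$ and (SCAL), its law does not depend on $\delta$.

\begin{lemma}\label{lem:typical}
Almost surely, for every $\delta$, the cell $C_\delta$ contains a one-sided neighborhood of $p$ on the past side of $\xi$.
\end{lemma}
\begin{proof}
We first show that $r$ is not a one-sided local minimum of $Y$. On the left of $r$ this follows from Lemma~\ref{lem:strong}, since it is true at time $0$ and can be read from the corners.

For the right side, let $B_\delta$, $\delta\in(0,1]$, be the event that the backward records of $Y$ seen from $r(1-\delta)$ accumulate at $r$ from the right. Then $B_1\subset B_\delta$. The two events have the same probability by Lemma~\ref{lem:strong} and scaling, so they agree a.s. Thus $B_1$ is independent of the surfaces after $r(1-\delta)$, for each $\delta$. Since $r(1-\delta)\downarrow r$ a.s., these surfaces together determine $B_1$. Hence $\bbP[B_1]\in\{0,1\}$.

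If $\bbP[B_1]=1$, then by scaling $r(x)$ would be a backward record of $Y$ from $0$ for every rational $x$. Every backward record of $X$ would then be one of $Y$, which is false. So a.s.\ no $B_\delta$ occurs. A right-sided local minimum of a Brownian path is strict on a short enough interval, and at $r$ it would imply $B_\delta$ for small $\delta$. This proves the claim.

It follows that no chord of $Y$ ends at $r$. No chord of $X$ inside $(-\infty,0]$ ends at $r$ either, because $A_0^-$ accumulates at $r$ from both sides. By the last part of Theorem~\ref{thm:mot}, $p$ is a prime end in the interior of the left boundary of one domain of the past, and this prime end is visited only at time $r$. By compactness, a small neighborhood of it is visited only at times close to $r$.
\end{proof}

We now compare two conformal coordinates near $p$. In the first one the lengths have a fixed law. In the second one the curve has a known law given $\mu$.

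For the first, let $V_\delta$ be the component of the interior of $C_\delta$ given by Lemma~\ref{lem:typical}. As a measurable function of the rescaled surface, choose a conformal map $\psi_\delta:V_\delta\to\bbH$ with $\psi_\delta(p)=0$ such that $\psi_\delta^{-1}$ sends $[-1,0]$ into $p([1-\delta,1])$ and $[0,1]$ into $p([1,1+\delta])$. For $K>1$ and $K\delta<1/2$, let $\alpha_{K,\delta}\in(0,1]$ be the number for which $\psi_{K\delta}$ sends $p(1-\delta)$ to $-\alpha_{K,\delta}$. If there is none, set $\alpha_{K,\delta}=1$. Its law depends only on $K$, and
\begin{equation}\label{eq:alpha}
\alpha_{K,\delta}\to0\quad\text{in probability as }K\to\infty.
\end{equation}

For the second, note that by Lemma~\ref{lem:lengths} the time at which $\xi$ reaches $\ell^-$-length $1$ is a stopping time, once the filtration of $\xi$ is enlarged by $\mu$. Let $\cG$ be the stopped $\sigma$-algebra. As $\mu$ is independent of $\fh$, (IG2) applies given $\cG$. Let $g$ be a $\cG$-measurable conformal map from the component of $\infty$ in $\widehat\C\setminus p([0,1])$ onto $\bbH$, sending the tip to $0$.

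The set $V_\delta$ is connected and disjoint from $\xi$, and it borders $\xi$ both just before and just after $p$. Hence the past side of $\xi$ just before $p$ is on the boundary of the component of $\infty$, and $g$ maps it to an interval ending at $0^-$. For small $\delta$ we may therefore set
\[
g_\delta=g/|g(p(1-\delta))|.
\]
Let $\fh_\delta$ be the field in the coordinate $g_\delta$, and let $\zeta_\delta$ be the image of $p([1,\infty))$. Write $\zeta_\delta^M$ for $\zeta_\delta$ stopped on leaving $B(0,M)$. Lengths of arcs in $\bbH$ always mean the lengths of their preimages.

\begin{lemma}\label{lem:blowup}
The following hold as $\delta\to0$.
\begin{enumerate}[(i)]
\item Given $\cG$, the restriction of $\fh_\delta$ to any bounded set converges in total variation. The limit is a GFF on $\bbH$ with constant boundary data on each half-line, and its flow line $\zeta$ from $0$ is an $\SLE_{\tk}(0;\rho)$ with $\rho\in\{0,2-\tk\}$.
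\item For each $M$, the variables $\delta^{-1}\ell^-(\zeta_\delta^M)$ are tight.
\item Fix $K$ and let $D^+=B(0,1/2)\cap\bbH$. On the event $\{\alpha_{K,\delta}\le1/2\}$, the maps $G_\delta=g_\delta\circ\psi_{K\delta}^{-1}$ are tight for locally uniform convergence on $D^+$, and their limits are conformal embeddings of $D^+$ in $\bbH$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By (IG2), in the coordinate $g$ the boundary data are constant on each side of $0$. On the left they take the usual value for a flow line, by the observation above. On the right they either do the same, or the force point of $\xi$ is at the tip. Near $0$ the field differs from the stated limit by a harmonic function vanishing on the real line. After rescaling and cutting off, its Dirichlet energy tends to $0$. The Cameron--Martin theorem gives (i).

(ii) and (iii). Let $\Omega$ be the component of $\C\setminus\xi$ containing the sets $V_\delta$. Let $\varphi:\Omega\to\bbH$ be a conformal map sending the past side of $p$ to $0$, and put $\varphi_\delta=\varphi/|\varphi(p(1-\delta))|$. The curve $\zeta$ does not hit the negative half-line. Let $\Theta$ map $\bbH$ conformally onto the domain on the left of $\zeta$, fixing $-1$, $0$ and $\infty$.

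The curve $\zeta$ is transient, and $\zeta_\delta$ does not return to $0$. By (i), we can therefore couple them so that, for each $M$, they agree in $B(0,M)$ with probability tending to $1$. Then $T_\delta=\varphi_\delta\circ g_\delta^{-1}\circ\Theta$ is univalent on larger and larger half-disks, is real on their diameters, and fixes $-1$ and $0$. By Schwarz reflection and the Koebe distortion theorem,
\begin{equation}\label{eq:T}
T_\delta\to\mathrm{id}\quad\text{locally uniformly on $\C$, in probability.}
\end{equation}
Likewise $F_\delta=\varphi_\delta\circ\psi_{K\delta}^{-1}$ extends by reflection to a univalent map on $\D$ with $F_\delta(0)=0$. If $\alpha=\alpha_{K,\delta}\le1/2$, then $F_\delta(-\alpha)=-1$. The distortion theorem then gives
\begin{equation}\label{eq:F}
F_\delta'(0)\asymp F_\delta(1/2)\asymp1/\alpha
\end{equation}
with universal constants. Since $G_\delta=\Theta\circ T_\delta^{-1}\circ F_\delta$, part (iii) follows.

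By~\eqref{eq:T}, the arc $\zeta_\delta^M$ corresponds under $\varphi_\delta$ to an interval $[0,t_\delta]$ with $t_\delta$ tight. The image of $p([1,1+K\delta])$ contains $[0,F_\delta(1/2)]$. By~\eqref{eq:alpha} and~\eqref{eq:F},
\[
\lim_{K\to\infty}\limsup_{\delta\to0}\bbP[\ell^-(\zeta_\delta^M)>K\delta]=0.
\]
This is (ii).
\end{proof}

\subsection{Matching the two lengths}

The function $x\mapsto\ell^+(p([0,x]))$ is increasing, so it has a finite derivative almost everywhere. By scaling, the probability of this at $x$ does not depend on $x>0$. Hence it a.s.\ has a derivative $\sigma\in[0,\infty)$ at $x=1$. Computing the derivative from the left and using Lemma~\ref{lem:lengths}, we see that \emph{$\sigma$ is $\cG$-measurable}. For an arc $J$, set
\[
\Err(J)=\sup_{J'\subset J}|\ell^+(J')-\sigma\ell^-(J')|,
\]
where the supremum is over sub-arcs. Computing the derivative from the right and using Lemma~\ref{lem:blowup}(ii), we get
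\begin{equation}\label{eq:err}
\delta^{-1}\Err(\zeta_\delta^M)\to0\quad\text{in probability, for each }M.
\end{equation}
We next transfer this estimate from the frontier to the other branches near $p$.

\begin{lemma}\label{lem:transfer}
Let $\Lambda\subset\bbH$ be compact, and let $\overline{B(z,b)}$ be a disk in its interior. Let $J_\delta$ be the arc of the flow line of $\fh_\delta$ from $z$ between its first exits from $B(z,b)$ and from $\Lambda$. Then $\delta^{-1}\Err(J_\delta)\to0$ in probability.
\end{lemma}
\begin{proof}
Write $\omega$ for the flow line from $z$, parametrized by capacity. For rational $u<v$, let $B_{u,v}$ be the event that $\omega$ stays in $\bbH$ up to time $v$ and
\[
\diam\omega([u,v])<\diam\omega((-\infty,v]).
\]

\emph{Step 1: Steering in the limiting field.} Condition on $\omega$ up to time $v$ and suppose that $B_{u,v}$ holds. We claim that $\zeta$ contains $\omega([u,v])$ with positive probability. The outer boundary of a compact set has the same diameter as the set. So a side of some arc of $\omega((-\infty,u))$ is exposed to the outside. Run $\zeta$ for a short time and join its tip to this side by a simple path. The height difference on arrival lies in $2\pi\chi\mathbb Z$. It changes by $\pm2\pi\chi$ each time the path makes an extra turn around $\omega((-\infty,v])$, so we can make it zero. By (IG3), with positive probability $\zeta$ merges into $\omega$ before $\omega(u)$. It then follows $\omega$.

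\emph{Step 2: Transfer of the estimate.} Return to $\fh_\delta$. Let $\cH$ be generated by $\cG$ and by $\omega$ up to time $v$. By Lemma~\ref{lem:lengths}, $\Err(\omega([u,v]))$ is $\cH$-measurable. Let $W_M$ be the event that $\zeta_\delta^M$ contains $\omega([u,v])$. Fix $\e>0$. By Step 1 and Lemma~\ref{lem:blowup}(i), there are $M$ and $c>0$ such that
\[
\bbP\big[B_{u,v},\ \bbP[W_M\mid\cH]<c\big]\le\e\quad\text{for all small }\delta.
\]
On $W_M$ we have $\Err(\omega([u,v]))\le\Err(\zeta_\delta^M)$. Therefore
\[
\bbP\big[B_{u,v},\ \Err(\omega([u,v]))>\e\delta\big]\le\e+c^{-1}\bbP\big[\Err(\zeta_\delta^M)>\e\delta\big].
\]
The last term tends to $0$ by~\eqref{eq:err}.

\emph{Step 3: Covering.} In the limiting field, the compact time interval between the two exits is a.s.\ covered by finitely many intervals $(u,v)$ for which $B_{u,v}$ holds. With probability close to $1$ they can be taken from a fixed finite list. By Lemma~\ref{lem:blowup}(i), the same is true for $\fh_\delta$ when $\delta$ is small. Since $\Err$ is subadditive, Step 2 gives the result.
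\end{proof}

Call an arc $J$ \emph{internal} to a time interval $I$ if it runs from the point given by a chord $(s_1,t_1)$ of $X$ to the point given by a chord $(s_2,t_2)$, where $s_2<s_1<t_1<t_2$ all lie in $I$. Both lengths of $J$ are then determined by the corners within $I$. The flow line from any interior point of $\eta([s_1,t_1])$ traverses $J$, and it stays in $\eta(I)$ until it has done so. The \emph{slope} of $J$ is $\ell^+(J)/\ell^-(J)$.

\begin{proof}[Proof of Proposition~\ref{prop:match}]
\emph{Step 1: Arcs with a fixed law.} By~\eqref{eq:alpha}, fix $K$ such that $E_\delta=\{\alpha_{K,\delta}\le1/2\}$ has probability at least $1/2$. As measurable functions of the rescaled surface of $C_{K\delta}$, choose a non-trivial compact interval $I$ with $\eta(I)\subset\psi_{K\delta}^{-1}(D^+)$, and a countable dense family $(J_i)$ of arcs internal to $I$. Then
\[
\ell^-(J_i)=\delta\,a_i,\qquad\ell^+(J_i)=\delta^{\theta_+/\theta_-}\,b_i,
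\]
where $a_i,b_i\in(0,\infty)$, and the joint law of $(1_{E_\delta},(a_i,b_i)_i)$ does not depend on $\delta$.

Fix $i$. In the coordinate $\psi_{K\delta}$, the cell $\eta(I)$ and the subtree $\eta([s_1,t_1])$ behind $J_i$ have a fixed law. The first is compact in $D^+$, and the second has non-empty interior. By Lemma~\ref{lem:blowup}(iii), we can choose a deterministic compact set $\Lambda\subset\bbH$ and a deterministic finite family of disks such that, on $E_\delta$ and outside an event of arbitrarily small probability, the following holds for small $\delta$. The set $g_\delta(\eta(I))$ lies in the interior of $\Lambda$, and the interior of $g_\delta(\eta([s_1,t_1]))$ contains one of the closed disks.

In that case $g_\delta(J_i)$ is contained in one of finitely many arcs to which Lemma~\ref{lem:transfer} applies. Hence
\begin{equation}\label{eq:slope}
1_{E_\delta}\big(\delta^{\theta_+/\theta_--1}b_i-\sigma a_i\big)\to0\quad\text{in probability.}
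\end{equation}

\emph{Step 2: The exponents agree.} Since $\sigma<\infty$, \eqref{eq:slope} forces $\theta_+\ge\theta_-$. Everything above applies equally with the past and the future exchanged. So $\theta_+=\theta_-$.

\emph{Step 3: The slope is constant.} Now~\eqref{eq:slope} shows that $1_{E_\delta}(b_i/a_i-b_j/a_j)\to0$ in probability. The law of this variable does not depend on $\delta$, so it vanishes a.s. Thus on $E_\delta$ all arcs internal to $I$ have the same slope.

Let $q$ be the probability that all arcs internal to $[0,1]$ have the same slope. By (STAT) and (SCAL), this probability is the same for every compact interval. Since $I$ contains a rational interval, $q>0$. The event for $[0,2]$ implies the events for $[0,1]$ and $[1,2]$, which are independent. So $q\le q^2$, and $q=1$. The slopes for $[0,1]$ and $[1,2]$ are then independent and a.s.\ equal, hence deterministic. Finally, every arc is a limit of arcs internal to large intervals.
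\end{proof}

\subsection{The boundary length process}

Rescale $\ell^-$ so that $\ell^+=\ell^-=:\ell$, and write $\theta=\theta_\pm$. Let $\lambda_s^\pm$ be the corresponding local time measure on $A_s^\pm$.

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
\emph{Step 1: Construction.} For rational $s<t$, set $L_0=0$ and
\begin{equation}\label{eq:L}
L_t-L_s=\lambda_t^-([s,t])-\lambda_s^+([s,t]).
\end{equation}
This is the length of $\xi^t$ minus the length of $\xi^s$, both taken up to their merge point. Because $\ell^+=\ell^-$, it is the increment of a height function on the left tree, and so it is additive.

The right side of~\eqref{eq:L} is $\cF_{[s,t]}$-measurable. Each of its terms has the law of $(t-s)^\theta$ times the local time at time $1$ of a stable regenerative set, which has all moments. By Kolmogorov's criterion $L$ extends to a continuous process. Define $R$ in the same way from the right tree. Then $Z=(L,R)$ is a continuous process with stationary independent increments. Each coordinate is self-similar with an index in $(0,1)$, so there is no drift.

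\emph{Step 2: $Z$ codes $\eta$.} Fix a rational $s$. By~\eqref{eq:L}, $L_u\ge L_s-\lambda_s^+([s,u])$ for all $u\ge s$. We claim that equality holds when $u\in A_s^+$. Let $u_n$ be the first multiple of $2^{-n}$ after $u$. Since $X_u=\min_{[s,u]}X$, the measure $\lambda_{u_n}^-$ gives no mass to $[s,u]$. Hence
\[
\lambda_{u_n}^-([s,u_n])\le\lambda_{u_n}^-([u_n-2^{-n},u_n]).
\]
By the moment bound and the Borel--Cantelli lemma, the right side tends to $0$, locally uniformly in $u$. This proves the claim, and gives
\[
\min\nolimits_{[s,t]}L=L_s-\lambda_s^+([s,t]),\qquad t\ge s.
\]
In particular $L$ is not constant. So it is a Brownian motion and $\theta=1/2$.

The forward record set of a Brownian motion is the set of points of decrease of its running minimum. For $L$ and the starting time $s$, this is the support of $\lambda_s^+$, which is $A_s^+$. In the same way the backward record set of $L$ is $A_s^-$. Now $u<v$ is a chord of a continuous function exactly when, for every rational $s\in(u,v)$, the time $v$ is a forward record and $u$ is a backward record from $s$. So $L$ and $X$ have the same chords. The same is true of $R$ and $Y$. Thus $Z$ codes $\eta$.

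\emph{Step 3: Non-degeneracy.} Suppose that $R=cL$ for a constant $c\ne0$. Then $L$ takes the same value at the two ends of any chord of $L$ or $R$. So $L=f\circ\eta$ for a continuous function $f:\C\to\R$ with $f(0)=0$. We show that $f$ is a function of $\mu$ alone.

For rational points $z,w$ inside one cell, $f(z)-f(w)$ is the difference of the lengths of $\xi_z$ and $\xi_w$ up to their merge point. These arcs lie in the cell. By Lemma~\ref{lem:lengths}, $\mu$ and $\fh|_U$ therefore determine $f$ up to an additive constant on each cell contained in an open set $U$. If $U$ is connected, they determine $f|_U$ up to an additive constant.

Fix $z\ne0$, and take $U$ to be the complement of a closed disk avoiding $0$ and $z$. We see that $f(z)$ is a.s.\ unchanged when a smooth function supported in that disk is added to $\fh$. By a partition of unity, the same holds for any function in $C_c^\infty(\C\setminus\{0,z\})$. Points are polar, so those supported in $B(0,N)$ are dense in $H_0^1(B(0,N))$. A Gaussian measure is ergodic under any dense subspace of its Cameron--Martin space. Hence $f(z)$ is determined by $\mu$ and the field outside $B(0,N)$, for every $N$. By tail triviality it is determined by $\mu$.

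Now $f\le0$ along $\xi_0$. The curve $\xi_0$ is independent of $\mu$, and by rotation and scale invariance it hits any given open set with positive probability. So $f\le0$ everywhere. This is impossible, as $L$ takes positive values.

Finally, \eqref{eq:L} commutes with shifts and scalings of time. So $(\eta,Z)$ satisfies (STAT), (SCAL) and (MARK), while (REM) is Lemma~\ref{lem:rem}.
\end{proof}

\section{Identification of the conformal structure}\label{sec:rigid}

In this section we prove Theorem~\ref{thm:welding} and deduce Theorem~\ref{thm:main}. Let $(\eta,Z)$ be as in Theorem~\ref{thm:welding}.

By (STAT) and (MARK), $Z$ is a Brownian motion with drift. By (SCAL) and the non-degeneracy assumption, the drift is zero, $\theta=1/2$, and the covariance matrix is invertible. After multiplying $L$ and $R$ by positive constants, $Z$ has the law in Theorem~\ref{thm:mot} for a unique $\gamma\in(0,2)$.

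Sample $(h,\fh,\eta^\circ)$ as in that theorem with this boundary length process, conditionally independently of $\eta$ given $Z$. From now on $\fh$ denotes the field generating $\eta^\circ$. The curves $\eta$ and $\eta^\circ$ are proper surjections which identify the same pairs of times. Hence
\[
\eta=\Phi\circ\eta^\circ
\]
for a homeomorphism $\Phi$ of $\C$ fixing $0$. Composing $\Phi$ with complex conjugation changes no $d_I$, so we may assume that $\Phi$ preserves orientation. We must show that it is conformal.

\subsection{Locality of the comparison map}

By a \emph{conformal invariant} of $\Phi|_U$ we mean a Borel function of $\Phi|_U$ which is unchanged when $\Phi$ is post-composed with a conformal embedding. We need two: the modulus of $\Phi(U)$ when $U$ is an annulus, and the integral over $U$ of the complex dilatation of $\Phi$ when $\Phi$ is quasiconformal there. The \emph{local data} on an open set are the restrictions to it of $h$ modulo constants and of $\fh$ modulo $2\pi\chi$.

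\begin{lemma}\label{lem:local}
Let $U$ be a bounded domain. The conditional law of a conformal invariant of $\Phi|_U$ given $(h,\fh)$ is a function of the local data on any neighborhood of $\overline U$. This function commutes with translations, rotations and dilations. Invariants attached to disjoint domains are conditionally independent.
\end{lemma}
\begin{proof}
For a compact interval $I$, let $\widehat Z_I$ be the increment of $Z$ on $I$, brought to $[0,1]$ by Brownian scaling. Reparametrize $d_I$ by $[0,1]$ as well. Let $\pi(\widehat Z_{[0,1]},\cdot)$ be the conditional law of $d_{[0,1]}$ given $\widehat Z_{[0,1]}$. Suppose that $I_1,\dots,I_n$ have disjoint interiors. By (STAT), (SCAL) and (MARK), the $d_{I_j}$ are independent given $Z$, with laws $\pi(\widehat Z_{I_j},\cdot)$. By our coupling, the same is true given $(h,\fh)$.

Cut each component of $(\eta^\circ)^{-1}(U)$ into a bi-infinite sequence of compact intervals. To do so, use one fixed partition of $(0,1)$ of this form, transport it affinely, and place an independent uniform cut point in each of its pieces. Call the resulting intervals $I_j$. The cells $\eta^\circ(I_j)$ form a locally finite cover of $U$. By Fubini's theorem, given $(h,\fh)$ and the cuts, the $d_{I_j}$ are still independent with laws $\pi(\widehat Z_{I_j},\cdot)$.

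Call an orientation-preserving embedding $\Psi:U\to\C$ a \emph{solution} if $\Psi\circ\eta^\circ$ has hyperbolic distances $d_{I_j}$ on each $I_j$. The map $\Phi|_U$ is a solution. If $\Psi$ is another, then $\Psi\circ\Phi^{-1}$ is conformal in the interior of each $\eta(I_j)$. Locally it is thus conformal off finitely many frontiers, and by (REM) it is conformal. So all solutions give the same value to a conformal invariant. This value is a function of the cells and the $d_{I_j}$. It is universally measurable, since a real invariant equals its infimum over all solutions.

It remains to check that the cells and the paths $\widehat Z_{I_j}$ are local. By (IG1), the local data determine the segments of $\eta^\circ$ in $U$ and their corners. They also determine $\mu_h|_U$ up to a constant factor. The increments of a Brownian motion are recovered from its record sets as in~\eqref{eq:L}, and the constant factor does not affect $\widehat Z_{I_j}$. The whole construction commutes with translations, rotations and dilations. Disjoint domains use disjoint time intervals.
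\end{proof}

\subsection{Quasiconformality}

Write $A(z,r)=\{w:r<|w-z|<2r\}$.

\begin{lemma}\label{lem:annuli}
There is $\delta>0$ such that a.s.\ every point of $\D\setminus\{0\}$ lies in arbitrarily small disks $B(z,r)$ with $\Mod\Phi(A(z,r))\ge\delta$.
\end{lemma}
\begin{proof}
Put $r_k=8^{-k}$, $\e=8^{-10}$, and
\[
q_\delta(z,r)=\bbP[\Mod\Phi(A(z,r))<\delta\mid h,\fh].
\]
By Lemma~\ref{lem:local}, this is one fixed function of the rescaled local data on $\{r/2<|w-z|<3r\}$. It decreases to $0$ as $\delta\downarrow0$. On compact subsets of $\D\setminus\{0\}$, the law of $h$ modulo constants is equivalent to that of a whole-plane GFF. So we may evaluate $q_\delta$ with a whole-plane GFF in place of $h$, and we do this first.

We claim that if $\delta$ is small, then for all $z$ and $n$,
\begin{equation}\label{eq:scales}
\bbP\big[q_\delta(z,r_k)>\e\text{ for at least half of the }k\in(n,2n]\big]\le C\,8^{-5n}.
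\end{equation}
Reveal the two fields outside $B(z,4r_k)$, for successive $k$. Call $k$ \emph{regular} if their harmonic extensions into this disk both oscillate by at most $M$ on $B(z,15r_k/4)$. By~\cite[Proposition 4.3]{MQ20} we can fix $M$ so that, outside an event of probability $C\,8^{-5n}$, at most $n/4$ of the $k\in(n,2n]$ are not regular.

At a regular $k$, we make the harmonic extensions bounded by subtracting a constant from $h$ and a multiple of $2\pi\chi$ from $\fh$. The Cameron--Martin theorem and the Cauchy--Schwarz inequality then bound the conditional probability of $\{q_\delta(z,r_k)>\e\}$ by a number $\e'(M,\delta)$ which tends to $0$ with $\delta$. This event is determined at the next step, because $4r_{k+1}=r_k/2$. The probability that it occurs at $n/4$ or more regular indices is therefore at most $2^n(\e')^{n/4}$. This proves~\eqref{eq:scales}.

A compact set $\Lambda\subset\D\setminus\{0\}$ contains $O(8^{4n})$ points of the grid $\frac12r_{2n}\mathbb Z^2$. By the Borel--Cantelli lemma, a.s.\ for all large $n$, each such point $z$ has $q_\delta(z,r_k)\le\e$ for at least $n/2$ of the $k\in(n,2n]$. By absolute continuity this also holds for the quantum cone.

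Now condition on $(h,\fh)$. For a given $z$, the moduli of the annuli $\Phi(A(z,r_k))$ are independent by Lemma~\ref{lem:local}. The probability that all of them, for $k\in(n,2n]$, are below $\delta$ is at most $\e^{n/2}=8^{-5n}$. A second application of the Borel--Cantelli lemma shows that, for large $n$, every grid point has such a $k$ with modulus at least $\delta$. Every point in the interior of $\Lambda$ is within distance $r_{2n}/2$ of a grid point of $\Lambda$ for large $n$. Exhausting $\D\setminus\{0\}$ by compact sets finishes the proof.
\end{proof}

\begin{proposition}\label{prop:qc}
Almost surely, $\Phi$ is quasiconformal on $\D\setminus\{0\}$.
\end{proposition}
\begin{proof}
Take $B(z,r)$ as in Lemma~\ref{lem:annuli}, and put $P=\Phi(\overline{B(z,r)})$. By Teichm\"uller's estimate for ring domains, the distance from $P$ to the complement of $\Phi(B(z,2r))$ is at least $c\diam P$, where $c=c(\delta)>0$. Let $E'$ be the open $(c\diam P)$-neighborhood of $P$. Its eccentricity is at most $1+1/c$. Its preimage lies between $B(z,r)$ and $B(z,2r)$, and so has eccentricity at most $2$. Theorem~\ref{thm:ecc} applies.
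\end{proof}

\subsection{Conformality and conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:welding}]
\emph{Step 1: The dilatation is a local function of the fields.} Let $\beta=\bar\partial\Phi/\partial\Phi$ on $\D\setminus\{0\}$, so that $|\beta|\le1$. Tile a disk $B\Subset\D\setminus\{0\}$, up to a null set, by disjoint open squares $Q_j$. By Lemma~\ref{lem:local}, the conditional variance of $\int_B\beta$ given $(h,\fh)$ is at most $\sum_j|Q_j|^2$. This can be made arbitrarily small. So $\int_B\beta$ equals its conditional expectation.

By Lemma~\ref{lem:local} again, the average $m(z,r)$ of $\beta$ over $B(z,r)$ is one fixed function $\Gamma$ of the rescaled local data on $B(z,2r)$. Rotating these data by an angle $\vartheta$ multiplies $\Gamma$ by $e^{2i\vartheta}$.

\emph{Step 2: The dilatation vanishes.} By Lebesgue's differentiation theorem and Fubini's theorem, for a.e.\ $z$ we have $m(z,r)\to\beta(z)$ a.s. For such $z$, the variable $\beta(z)$ is measurable with respect to the germ of the local data at $z$, and so it is deterministic.

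On the other hand, as $r\to0$ the rescaled local data at $z$ converge in total variation to those of two independent whole-plane fields. The law of the latter is rotation invariant, where $\fh$ is rotated by the coordinate change rule of imaginary geometry. Hence the limiting law of $m(z,r)$ is rotation invariant. Being a point mass, it is the point mass at $0$. So $\beta=0$ almost everywhere. By Weyl's lemma $\Phi$ is conformal on $\D\setminus\{0\}$, and hence on $\D$.

\emph{Step 3: From the disk to the plane.} The map $\Phi$ is conformal in the interior of $\eta^\circ([-T,T])$ exactly when $\eta$ and $\eta^\circ$ have the same function $d_{[-T,T]}$. By (SCAL) and Theorem~\ref{thm:mot}, the probability of this event does not depend on $T$. By Step 2 it tends to $1$ as $T\to0$. So it equals $1$ for all $T$. These interiors exhaust $\C$, so $\Phi$ is a conformal automorphism of $\C$ fixing $0$. That is, $\Phi(z)=az$.
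\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The quantum cone has the three properties by Theorem~\ref{thm:mot}.

Conversely, assume the three properties. By Proposition~\ref{prop:Z} and Theorem~\ref{thm:welding}, $\eta$ is the image under a similarity of a space-filling $\SLE_{16/\gamma'^2}$ curve $\eta^\circ$ on a $\gamma'$-quantum cone, for some $\gamma'\in(0,2)$. The process $L$ codes the left tree of both curves, so the similarity preserves orientation and $\eta=a\eta^\circ$. The frontiers of space-filling $\SLE_\kappa$ have Hausdorff dimension $1+2/\kappa$~\cite{Bef08}, so $16/\gamma'^2=\kappa$ and $\gamma'=\gamma$. Finally, $\mu$ and $\mu_h$ are the images of Lebesgue measure under $\eta$ and $\eta^\circ$. Hence $\mu$ is the image of $\mu_h$ under $z\mapsto az$.
\end{proof}

\end{document}
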